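# A central limit theorem for the cube method

Claude

*Autonomous unpublished manuscript*

**Abstract.** The cube method of Deville and Tillé draws balanced samples with prescribed inclusion probabilities. We prove a design-based central limit theorem for it when the flight directions are uniformly random. The theorem allows general auxiliary variables, unequal probabilities, vanishing sampling fractions and a growing number of constraints, and it assumes no outcome model. The variance is the time integral of a regression residual sum of squares, weighted by Brownian survival probabilities. The Deville–Tillé approximation is asymptotically exact for equal or small probabilities. In general it is conservative, by a factor of at most π/2. For the "fast" choice of directions the central limit theorem is false, even on a randomly ordered population.

## 1. The problem and previous results

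Units $k=1,\dots,N$ have inclusion probabilities $p_k\in(0,1)$, auxiliary vectors $x_k$ and outcomes $y_k$, all deterministic. Put
$$a_k=x_k/p_k,\qquad f_k=y_k/p_k,\qquad \mathcal L=\{(a_k'\beta)_{k\le N}:\beta\}\subset\mathbb R^N,\qquad d=\dim\mathcal L .$$
For a sample $S\in\{0,1\}^N$, the error of the Horvitz–Thompson estimator of $\sum_k y_k$ is
$$D=f\cdot(S-p).$$

The cube method [7] starts at $z_0=p$. Let $A_t=\{k:0<z_{t,k}<1\}$ be the set of undecided units. A *flight step* chooses a direction $u_t\ne0$ supported on $A_t$ and orthogonal to $\mathcal L$. Let $\lambda_t^\pm$ be the largest numbers with $z_t\pm\lambda_t^\pm u_t\in[0,1]^N$. Then
$$z_{t+1}=z_t+\Delta_t,\qquad \Delta_t=\lambda_tu_t,$$
where $\lambda_t\in\{\lambda_t^+,-\lambda_t^-\}$ is drawn with conditional mean zero. Each step decides at least one unit. When no direction remains, at most $d$ units are undecided, and a *landing phase* rounds them without bias.

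The method leaves the direction free. We study two choices.

* **Uniform directions:** $u_t=P_tg_t$, where $P_t$ is the orthogonal projection onto the admissible subspace and the $g_t$ are independent standard Gaussian vectors.
* **Fast directions** [5]: $u_t$ is supported on the first $d+1$ undecided units of a list.

Confidence intervals are commonly based on a normal approximation and on the variance formula of Deville and Tillé [8]. Write $v(x)=x(1-x)$ and $\|\mu\|_v^2=\sum_kv(p_k)\mu_k^2$. Up to degrees-of-freedom factors, their basic approximation and its estimator are
$$V=\min_{\ell\in\mathcal L}\|f-\ell\|_v^2,\qquad \widehat V=\min_{\ell\in\mathcal L}\sum_kS_k(1-p_k)(f_k-\ell_k)^2 .$$
These were derived heuristically, by treating the design as conditioned Poisson sampling.

To my knowledge, the best previous results are the following.

* Chauvet [4] proved a central limit theorem for ordered pivotal sampling. This is the fast method with sample size as the only constraint. He left open "a central-limit theorem for the cube method and an arbitrary set of auxiliary variables".
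* Davezies, Hollard and Vergara Merino [6] obtained normality for fixed $d$ and i.i.d. units. They assume that conditional mean outcomes are linear in the balancing variables, and they rely on a conjectured Poisson approximation. They conjecture that linearity can be removed.
* Central limit theorems are known for other designs, including rejective sampling [9] and the Gram–Schmidt walk [3, 11]. The hypothesis in [3] forces $d=o(N^{1/5})$.

## 2. Results

All data may depend on $N$, and $V>0$. Put $L=\log N$ and $\mathcal M=\mathcal L+\mathbb Rf$. Define the maximal leverage
$$h=\max_{0\neq\mu\in\mathcal M}\|\mu\|_\infty^2/\|\mu\|_v^2 .$$
We assume
$$h=O(L^{-14}),\qquad \|f\|_v^2=O(V).\tag{H}$$
The first condition says that no unit dominates. The second says that the regression of $f$ on $\mathcal L$ is not asymptotically perfect.

Let $q(x,s)$ be the probability that standard Brownian motion started at $x$ stays in $(0,1)$ until time $s$. Define
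$$\boxed{\ \sigma^2=\int_0^\infty\min_\beta\sum_{k=1}^Nq(p_k,s)\,(f_k-a_k'\beta)^2\,ds.\ }$$

**Theorem 1.** Assume (H), use uniform directions, and suppose that one of the following holds.

(a) The flight is run to its end, any landing is used, and $d\|f\|_\infty=o(\sqrt V)$.

(b) The flight is stopped once at most $m=2d+\lceil L^2\rceil$ units are undecided. These are rounded by a martingale in the cube that moves at most two coordinates per step. Also $dL^2\|f\|_\infty^2=o(V)$.

Then $D/\sigma\Rightarrow N(0,1)$ and $\operatorname{Var}(D)/\sigma^2\to1$.

Case (b) includes independent rounding, and also pivotal rounding, which preserves an integer sample size.

**Theorem 2.**

(i) Always $\frac2\pi V\le\sigma^2\le V$. If the $p_k$ are equal, then $\sigma^2=V$. If $\max_kp_k\to0$, then $\sigma^2/V\to1$. There are populations satisfying (H) and (a) for which $\sigma^2/V$ is a constant less than $1$.

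(ii) Assume the hypotheses of Theorem 1, and in case (a) also $dh\to0$. Then $\widehat V/V\to1$ in probability.

Consequently the usual normal intervals have at least nominal asymptotic coverage. They have exactly nominal coverage for equal or uniformly small probabilities.

**Theorem 3.** With fast directions, there are populations with $d=1$ satisfying (H) and (a) for which $D/\sqrt V$ has a non-normal limit.

(i) For a fixed list and $p_k\equiv\frac12$, the limit can be $\frac12\delta_0+\frac12N(0,2)$.

(ii) For a uniformly shuffled list, the limit can be the normal mixture $N(0,\Lambda)$, where
$$\Lambda=\tfrac{16}{15}(1-|U_1-U_2|)+\tfrac{34}{33}|U_1-U_2|>1$$
and $U_1,U_2$ are independent and uniform on $[0,1]$.

**Range of dimensions.** Put $n=\sum_kv(p_k)$. Consider the regular situation $h=O(d/n)$ and $V\asymp n\|f\|_\infty^2$. Then (H) holds for $d=O(n/L^{14})$, and case (b) needs nothing more. Case (a) also needs $d=o(\sqrt n)$, which makes a worst-case landing negligible. The exponent 14 is not optimized.

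**Experiments.** In the setting of [6], the Horvitz–Thompson error for the sample average treatment effect is $D/N$, with $f_k=Y_k(1)/p_k+Y_k(0)/(1-p_k)$. Suppose that $d$ is fixed, the units are i.i.d., and $p_k$ is bounded away from 0 and 1. Suppose also that $(a_k,f_k)$ has a moment of order greater than two and that $f_k$ is not almost surely linear in $a_k$. By the strong law and Borel–Cantelli, (H) and (a) hold almost surely. Thus, for uniform directions, normality needs neither the linear model nor the Poisson conjecture.

**Method.** We work with regression residuals, as in the analysis of model-assisted estimators of curves by Cardot, Goga and Lardin [2]. They reduce the error to the residuals of a time-indexed regression. They put a floor under the eigenvalues of the sample Gram matrix, show that the floor is rarely reached, and control the regression uniformly in time.

Our proof has a similar structure. Here time is the internal clock of the algorithm, and the "sample" is the set of undecided units. The identity
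$$|P_tf|^2=\min_\beta\sum_{k\in A_t}(f_k-a_k'\beta)^2$$
turns the flight into such a time-indexed regression. The martingale representation of the variance was used for simulation in [1], and projected Gaussian walks with small steps appear in [12]. In the cube method every step runs to the boundary, so its length depends on its direction. Lemma 1 deals with this dependence.

## 3. Preliminaries

Until Section 8, scale $f$ so that $V=1$. Let $e\in f+\mathcal L$ be the residual with $\|e\|_v=1$. Then $f\cdot\Delta_t=e\cdot\Delta_t$ during the flight. We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, and $\mu_A$ for $\mu$ with its entries outside $A$ set to zero.

Choose a $\|\cdot\|_v$-orthonormal basis of $\mathcal M$, with rows $b_k\in\mathbb R^r$, where $r=d+1\le N$. Put $M_k=b_kb_k'$. Then
$$\sum_kv(p_k)M_k=I,\qquad \|M_k\|\le h .$$
Let $\mathcal X\subset\mathbb R^r$ be the set of coordinate vectors of $e+\mathcal L$. For $G\succeq0$ define
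$$R(G)=\min_{x\in\mathcal X}x'Gx .$$
The function $R$ is monotone and positively homogeneous, and $R(I)=1$. Also $R(G)\le x_0'Gx_0$, where the unit vector $x_0$ represents $e$. Set
$$G_t=\sum_{k\in A_t}M_k,\qquad H_t=\sum_kv(z_{t,k})M_k,\qquad \Gamma(s)=\sum_kq(p_k,s)M_k .$$
Then $|P_te|^2=R(G_t)$ and $\sigma^2=\int_0^\infty R(\Gamma(s))\,ds$.

### Brownian facts

With $\kappa_j=j^2\pi^2/2$, we have the classical formulas
$$q(x,s)=\sum_{j\text{ odd}}\frac4{j\pi}e^{-\kappa_js}\sin(j\pi x),\qquad \int_0^\infty q(x,s)\,ds=v(x).$$
On $[0,1]$ we have $\pi v(x)\le\sin\pi x\le4v(x)$ and $|\sin j\pi x|\le j\sin\pi x$. Applying the killed heat semigroup to $1\ge\sin\pi x$ gives $q(x,s)\ge e^{-\kappa_1s}\sin\pi x$. Hence $q/v$ extends continuously to $[0,1]\times(0,\infty)$, and
$$\pi e^{-\kappa_1s}\le\frac{q(x,s)}{v(x)}\le\frac{16}\pi\sum_{j\text{ odd}}e^{-\kappa_js}.\tag{1}$$
The upper bound is integrable on $(0,\infty)$. So $\int_0^\infty\Gamma=I$, and this integral converges uniformly in $N$.

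**Proof of Theorem 2(i).** We have $\sigma^2\le\int x_0'\Gamma x_0=1$. By (1), $\sigma^2\ge\pi/\kappa_1=2/\pi$. If the $p_k$ are equal, $\Gamma(s)$ is scalar and $\sigma^2=1$. If $\bar p=\max_k p_k\to0$, then dominated convergence gives
$$\sigma^2\ge\int_0^\infty\min_{0\le x\le\bar p}\frac{q(x,s)}{v(x)}\,ds\to1 .$$

For the last claim take $a_k=1$. Give half the units $(p_k,f_k)=(\frac12,1)$ and the other half $(\frac14,0)$. The ratio $\sigma^2/V$ does not depend on $N$. The unique minimizer at time $s$ is
$$\beta(s)=\frac{q(\frac12,s)}{q(\frac12,s)+q(\frac14,s)} .$$
It has different limits at $0$ and $\infty$. No constant $\beta$ is optimal at almost all times, so $\sigma^2<V$. ∎

### Standard tools

**(T1)** [14] A centred Gaussian symmetric $r\times r$ matrix $Z$ satisfies $\mathbb P(\|Z\|\ge x)\le2r\exp(-x^2/(2\|\mathbb EZ^2\|))$.

**(T2)** (Matrix Freedman inequality [13].) Let $Y_t$ be a symmetric $r\times r$ matrix martingale with $Y_0=0$, increments of norm at most $b$, and predictable quadratic variation $W_t$. Then
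$$\mathbb P(\exists t:\|Y_t\|\ge x,\ \|W_t\|\le y)\le2r\exp\Big(-\frac{x^2}{2y+2bx/3}\Big).$$

**(T3)** A $\rho$-Lipschitz function of a standard Gaussian vector has variance at most $\rho^2$. It deviates from its mean by more than $\rho x$ with probability at most $2e^{-x^2/2}$.

**(T4)** [10] If a martingale difference array satisfies $\sum_t\mathbb E_t\xi_t^2\to1$ in probability and $\sum_t\mathbb E\xi_t^4\to0$, then $\sum_t\xi_t\Rightarrow N(0,1)$.

Here $\mathbb E_t$ conditions on the past before step $t$. An event concerning one step is *likely* if its conditional probability is $1-O(N^{-20})$. "With high probability" (w.h.p.) means with probability $1-O(N^{-10})$. There are at most $N$ steps, so likely events hold at all steps w.h.p. Throughout, $N$ is large, and constants $C$ and terms $o(1)$ are uniform over states.

## 4. One step

Put $\varepsilon=L^{-5}$ and $\theta=h/\varepsilon=O(L^{-9})$. Call a state $z$ *regular* if
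$$G\succeq\varepsilon I,\qquad H\preceq2I .$$
In a regular state,
$$\|\mu\|_\infty^2\le\theta|\mu_A|^2\quad(\mu\in\mathcal M),\qquad |A|\ge r/\theta>m.\tag{2}$$
The second inequality follows from $r\varepsilon\le\operatorname{tr}G\le h|A|$.

Fix a regular state and drop the index $t$. Put
$$\bar\lambda=\max(\lambda^+,\lambda^-),\qquad w=\lambda^+\lambda^-=\mathbb E[\lambda^2\mid g],\qquad \zeta=\frac{e\cdot u}{|Pe|}.$$

**Lemma 1.** There is a deterministic sequence $\eta=\eta_N\to0$ such that every regular state has a likely event $\mathcal E$, determined by $g$, with the following properties. Write $c=\mathbb E[w1_{\mathcal E}]$.

1. On $\mathcal E$ we have $\|g\|_\infty\le C\sqrt L$, $\|u-g_A\|_\infty\le CL^{-4}$, $\bar\lambda\le\eta$ and $\bar\lambda^2\|G\|\le\eta$.
2. $\mathbb E[w1_{\mathcal E}\zeta^2]=(1+o(1))c+O(N^{-10})$ and $\mathbb E[w1_{\mathcal E}\zeta^4]\le Cc+O(N^{-10})$.
3. For every linear form $X$ in $g$, $\ \mathbb E[w1_{\mathcal E}X^2]\le(CLc+N^{-10})\,\mathbb EX^2$.

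*Proof.* We let $\mathcal E$ be the intersection of the likely events named below.

*Part 1.* We have $u=g_A-\Pi g$, where $\Pi$ projects onto $\{\ell_A:\ell\in\mathcal L\}$. By (2), $\Pi_{kk}\le\theta$. Gaussian tails make the first two bounds likely. Also
$$\mathbb P\big(\|g_A\|_\infty<\sqrt{\log L}\big)\le(1-1/L)^{|A|},$$
so it is likely that $\bar\lambda\le1/\|u\|_\infty\le2/\sqrt{\log L}$.

Let $B$ consist of the $\lceil L^2\rceil$ undecided coordinates closest to $\{0,1\}$, and let $\delta$ be the largest of their distances to $\{0,1\}$. Let $s_k=\pm1$ point from $z_k$ towards a nearest endpoint. The event
$$\mathcal B=\Big\{\max_{k\in B}s_ku_k\ge1,\ \ \max_{k\in B}(-s_ku_k)\ge1\Big\}$$
is likely, since $\mathbb P(\max_B(\pm s_kg_k)<2)\le e^{-L^2/C}$. On $\mathcal B$ we have $\bar\lambda\le\delta$. For $k\in A\setminus B$ we have $v(z_k)\ge\delta/2$, so
$$\|G\|\le|B|h+2\|H\|/\delta\le5/\delta .$$
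Thus $\bar\lambda^2\|G\|\le5\bar\lambda$. Take $\eta=10/\sqrt{\log L}$.

*Part 2.* Let $\tilde P$ project onto the admissible directions that vanish on $B$. Then $\tilde Pe=\mu_{A\setminus B}$ for some $\mu\in e+\mathcal L$. By (2),
$$|Pe|^2\le|\mu_A|^2\le|\tilde Pe|^2/(1-|B|\theta).$$
Put $\omega=\tilde Pe/|\tilde Pe|$ and $\tilde\zeta=\omega\cdot g$. Then $\|\omega\|_\infty^2\le2\theta$. The standard Gaussians $\zeta$ and $\tilde\zeta$ have correlation $|\tilde Pe|/|Pe|$, so
$$\mathbb E(\zeta-\tilde\zeta)^2\le2|B|\theta=O(L^{-7}).$$
It is therefore likely that $|\tilde\zeta|\le C\sqrt L$ and $|\zeta-\tilde\zeta|\le CL^{-3}$. In that case $\zeta^j=\tilde\zeta^j+o(1)$ for $j=2,4$.

The vector $u^\circ=u-\tilde\zeta\omega$ is independent of $\tilde\zeta$. It agrees with $u$ on $B$, so it determines $\mathcal B$. We have $\lambda^\pm=1/F(\pm u)$ for the sublinear function
$$F(x)=\max_{k\in A}\max\Big\{\frac{x_k}{1-z_k},\frac{-x_k}{z_k}\Big\}.$$
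Since $\omega_B=0$, we have $F(\pm\omega)\le\|\omega\|_\infty/\delta$. On $\mathcal B$ we have $F(\pm u^\circ)\ge1/\delta$. Hence on $\mathcal E$,
$$\Big|\frac{F(\pm u)}{F(\pm u^\circ)}-1\Big|\le|\tilde\zeta|\,\|\omega\|_\infty=o(1).$$
So $w=(1+o(1))w^\circ$ on $\mathcal E$, where
$$w^\circ=\frac{1_{\mathcal B}}{F(u^\circ)F(-u^\circ)}\le1$$
is independent of $\tilde\zeta$. By Cauchy–Schwarz, $\mathbb E[w^\circ\tilde\zeta^j1_{\mathcal E^c}]=O(N^{-10})$. Therefore, for $j=0,2,4$,
$$\mathbb E[w1_{\mathcal E}\zeta^j]=(\mathbb E\tilde\zeta^j+o(1))\,\mathbb Ew^\circ+O(N^{-10}).$$
Comparing $j=2,4$ with $j=0$ proves part 2.

*Part 3.* Split according to whether $X^2\le CL\,\mathbb EX^2$. On the complement use $w1_{\mathcal E}\le1$ and the Gaussian tail. ∎

## 5. The Gram matrix of the undecided units

Define the clock $T_t=\sum_{j<t}\lambda_j^2$ and the horizon $s_*=\frac38\log L$. Let $\tau$ be the first $t$ at which one of the following happens:

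* $z_t$ is not regular;
* $\|\sum_{j<t}\lambda_j^2G_j\|>2$;
* $T_t\ge s_*$.

Let $\tau_*$ be the first $t$ with $|A_t|\le m$. By (2), $\tau\le\tau_*$. For $t<\tau$, let $\mathcal E_t$ and $c_t$ be given by Lemma 1.

**Lemma 2.** Let $\alpha_{t,k}$ be bounded by a constant and determined before step $t$. Put $Y_t=\sum_{j<t}\sum_k\alpha_{j,k}\Delta_{j,k}M_k$. Then w.h.p.
$$\max_{t\le\tau}\|Y_t\|\le\nu:=CL^{-11/2}.$$

*Proof.* We first show that w.h.p.
$$\Big\|\sum_{t<\tau}c_tG_t\Big\|\le CL.\tag{3}$$
The matrices $U_t=\lambda_t^2G_t1_{\mathcal E_t}1_{t<\tau}$ satisfy $0\preceq U_t\preceq I$ and $\sum_tU_t\preceq3I$. Their conditional means are $\bar U_t=c_tG_t1_{t<\tau}$. The martingale $\sum(\bar U_t-U_t)$ has increments of norm at most 1 and predictable variation at most $\sum\bar U_t$. When $\|\sum\bar U_t\|$ first reaches $x$, the martingale has norm at least $x-3$, and its variation has norm at most $x+1$. Now (T2) with $x=CL$ gives (3).

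Put $Z_t=\sum_k\alpha_{t,k}u_{t,k}M_k$. The covariance of $u_t$ is at most the coordinate projection onto $A_t$, so
$$\mathbb E_tZ_t^2\preceq\sum_{k\in A_t}\alpha_{t,k}^2M_k^2\preceq ChG_t.\tag{4}$$
By (T1), the event $\mathcal E_t'=\mathcal E_t\cap\{\|Z_t\|^2\le ChL\|G_t\|\}$ is likely. It is determined before $\lambda_t$ is drawn. Hence
$$X_t=\lambda_tZ_t1_{\mathcal E_t'}1_{t<\tau}$$
are martingale differences, and w.h.p. they are the increments of $Y$ up to $\tau$.

Lemma 1(1) gives $\|X_t\|\le C\sqrt{hL}$. Apply Lemma 1(3) to each coordinate of $Z_tx$, for arbitrary $x\in\mathbb R^r$. With (4) this gives
$$\mathbb E_tX_t^2\preceq Ch(Lc_t+N^{-10})G_t1_{t<\tau}.$$
By (3) and $\|G_t\|\le N$, the total predictable variation has norm at most $ChL^2$ w.h.p. So (T2) bounds the martingale by $C\sqrt hL^{3/2}$ w.h.p. ∎

**Lemma 3 (discrete Itô formula).** Fix $\varphi\in C^3[0,1]$ and put $\Phi_t=\sum_k\varphi(z_{t,k})M_k$. Let $Y$ be as in Lemma 2, with $\alpha_{t,k}=\varphi'(z_{t,k})$. W.h.p., for all $t<\tau$,
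$$\Phi_{t+1}-\Phi_t=Y_{t+1}-Y_t+\lambda_t^2\Big(\frac12\sum_{k\in A_t}\varphi''(z_{t,k})M_k+\mathrm{Err}_t\Big),$$
where $-o(1)G_t\preceq\mathrm{Err}_t\preceq o(1)G_t$.

*Proof.* Fix a regular state. The matrices $\tilde M_k=G^{-1/2}M_kG^{-1/2}$, for $k\in A$, sum to $I$ and have norm at most $\theta$.

Truncate the $g_k$ at $C\sqrt L$. It is likely that this changes none of them, and it changes their moments by $o(1)$. Apply (T2) to the centred versions of
$$\sum_{k\in A}\varphi''(z_k)g_k^2\tilde M_k\qquad\text{and}\qquad\sum_{k\in A}|g_k|^3\tilde M_k .$$
The summands are independent with norm $O(\theta L^{3/2})$, and the total variance is $O(\theta)$. So it is likely that
$$\Big\|\sum_{k\in A}\varphi''(z_k)(g_k^2-1)\tilde M_k\Big\|=o(1),\qquad\sum_{k\in A}|g_k|^3\tilde M_k\preceq CI .$$
On $\mathcal E$, replacing $g_k$ by $u_k$ changes $g_k^2$ and $|g_k|^3$ by $o(1)$, uniformly in $k\in A$. Now use Taylor's formula. Its remainder at coordinate $k$ is at most $C\eta\lambda^2|u_k|^3$. ∎

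We next show that the eigenvalue floor is not reached before the horizon.

**Lemma 4.** W.h.p.,
$$T_\tau\ge s_*,\qquad\|H_\tau\|\le2L^{-9/8},\qquad\sum_{t<\tau}\lambda_t^2G_t\preceq(1+o(1))I.\tag{5}$$

*Proof.* Work on the event where all $\mathcal E_t$, $t<\tau$, hold and Lemmas 2 and 3 apply to the two functions below.

Take $\varphi=v$, so that $\varphi''/2=-1$. Sum Lemma 3 and use $H_0=I$ and $H_\tau\succeq0$. This gives the third claim. Since $G_t\succeq4H_t$, we also have
$$H_{t+1}\preceq(1-3\lambda_t^2)H_t+Y_{t+1}-Y_t .$$
Hence $\tilde H_t=H_t-Y_t-\nu I$ satisfies $\tilde H_{t+1}\preceq(1-3\lambda_t^2)\tilde H_t$. It follows that
$$H_\tau\preceq(e^{-3T_\tau}+2\nu)I.\tag{6}$$

Now take $\varphi=v+2v^2$. Then $v\le\varphi\le1_{(0,1)}$ and $\varphi''/2=1-12v\ge1-12\varphi$. The constant term 1 absorbs $\mathrm{Err}_t$. With the corresponding $Y$,
$$\Phi_{t+1}\succeq(1-12\lambda_t^2)\Phi_t+Y_{t+1}-Y_t .$$
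Apply the same argument to $\Phi_t-Y_t+\nu I$, using $\Phi_0\succeq I$ and $1-12\lambda_t^2\ge e^{-13\lambda_t^2}$. This gives
$$G_\tau\succeq\Phi_\tau\succeq(e^{-13T_\tau}-2\nu)I .$$
Since $T_\tau\le s_*+\eta^2$ and $e^{-13s_*}=L^{-39/8}$, we obtain $G_\tau\succeq L^{-5}I$.

Thus $z_\tau$ is regular, and the second stopping rule does not apply either. Therefore $T_\tau\ge s_*$, and (6) gives the remaining claim. ∎

**Lemma 5.** $\sum_{t<\tau}\lambda_t^2R(G_t)-\sigma^2\to0$ in probability.

*Proof.* Write $G(s)=G_t$ for $T_t\le s<T_{t+1}$, and similarly for other processes. The sum equals $\int_0^{T_\tau}R(G(s))\,ds$.

*Step 1: a lower bound on $G(s)$.* Fix $j$ and apply Lemma 3 to $\varphi(x)=\sin j\pi x$. By (5), the accumulated error terms are $o(1)$. Before $\tau$ we have $\|\Phi_t\|\le4j\|H_t\|\le8j$, and the clock increments are at most $\eta^2$. So w.h.p., uniformly in $s<s_*$,
$$\Phi(s)=\Phi(0)-\kappa_j\int_0^s\Phi(s')\,ds'+o(1).$$
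Solving this linear equation gives $\Phi(s)=e^{-\kappa_js}\Phi(0)+o(1)$, uniformly.

The Fejér means of the square wave satisfy
$$\sum_{j<J,\ j\text{ odd}}\Big(1-\frac jJ\Big)\frac4{j\pi}\sin j\pi x\le1_{(0,1)}(x)\qquad(0\le x\le1).$$
Let $q_J(x,s)$ be this sum with the factors $e^{-\kappa_js}$ inserted. For fixed $J$ we obtain
$$G(s)\succeq\sum_kq_J(p_k,s)M_k-o(1)I .$$
Moreover,
$$\frac{|q_J(x,s)-q(x,s)|}{v(x)}\le\frac{16}\pi\sum_{j}\min(1,j/J)\,e^{-\kappa_js}.$$
The right side tends to 0 as $J\to\infty$, uniformly for $s$ bounded away from 0. By the lower bound in (1), for each fixed compact interval $K\subset(0,\infty)$ and each $\alpha\in(0,1)$, w.h.p.
$$G(s)\succeq(1-\alpha)\Gamma(s)\quad\text{for all }s\in K.\tag{7}$$

*Step 2: convergence of time integrals.* For any compact interval $K'\supset K$ in $(0,\infty)$, (5) and (7) give
$$\int_KG\preceq(1+o(1))I-(1-\alpha)\int_{K'\setminus K}\Gamma .$$
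Let $K'$ exhaust $(0,\infty)$ and let $\alpha\to0$. Since $\int_0^\infty\Gamma=I$ uniformly in $N$, this bound and (7) imply
$$\Big\|\int_K(G-\Gamma)\Big\|\to0\quad\text{in probability.}\tag{8}$$

*Step 3: the regression.* Given $\alpha$, use (1) to choose $K$ with $\int_{K^c}\Gamma\preceq\alpha I$ for all $N$. By (7), w.h.p.
$$\int_0^{T_\tau}R(G)\ge(1-\alpha)(\sigma^2-\alpha).$$

For the upper bound, split $K$ into finitely many intervals $K_i$, independent of $N$, such that $\Gamma(s)\preceq(1+\alpha)\Gamma(s')$ for $s,s'\in K_i$. This is possible because $q/v$ is positive and uniformly continuous on $[0,1]\times K$. Let $x^{(i)}\in\mathcal X$ attain $R(\Gamma(s))$ at one point $s\in K_i$. By (1), $|x^{(i)}|$ is bounded. So (8) gives
$$\int_{K_i}R(G)\le x^{(i)\prime}\Big(\int_{K_i}G\Big)x^{(i)}\le(1+\alpha)^2\int_{K_i}R(\Gamma)+o_P(1).$$
By (5), (8) and $R(G)\le x_0'Gx_0$, the set $[0,T_\tau)\setminus K$ contributes at most $\alpha+o_P(1)$. Let $\alpha\to0$. ∎

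## 6. Proof of Theorem 1

Decompose
$$D=e\cdot(z_\tau-p)+f\cdot(z_{\tau_*}-z_\tau)+f\cdot(S-z_{\tau_*}).\tag{9}$$
We show that the first term has the stated limit law and variance, and that the other two tend to 0 in mean square. This suffices because $2/\pi\le\sigma^2\le1$.

### The main term

Put
$$\xi_t=\lambda_t(e\cdot u_t)1_{\mathcal E_t}1_{t<\tau},\qquad\gamma_t=\lambda_t^2R(G_t)1_{\mathcal E_t}1_{t<\tau},\qquad\bar\gamma_t=\mathbb E_t\gamma_t .$$
The $\xi_t$ are martingale differences. Their sum equals $e\cdot(z_\tau-p)$ w.h.p., and both quantities are bounded by $N^2$. So their difference tends to 0 in mean square.

We always have $0\le\gamma_t\le\eta$ and $\sum_t\gamma_t\le3$. Hence
$$\mathbb E\Big(\sum_t(\gamma_t-\bar\gamma_t)\Big)^2\le3\eta .$$
With Lemma 5, this gives $\mathbb E|\sum_t\bar\gamma_t-\sigma^2|\to0$.

Lemma 1(2), together with $\lambda_t^2R(G_t)\le\eta$ on $\mathcal E_t$ and $R(G_t)\le N$, gives
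$$\mathbb E_t\xi_t^2=(1+o(1))\bar\gamma_t+O(N^{-9}),\qquad\mathbb E_t\xi_t^4\le C\eta\bar\gamma_t+O(N^{-9}).$$
Thus $\mathbb E|\sum_t\mathbb E_t\xi_t^2-\sigma^2|\to0$ and $\sum_t\mathbb E\xi_t^4\to0$. By (T4), $\sum_t\xi_t/\sigma\Rightarrow N(0,1)$. Also $\mathbb E(\sum_t\xi_t)^2=\sigma^2+o(1)$.

### The rest of the flight

Put $\rho=\|f\|_\infty$. By (H), $\rho^2\le Ch$. In both cases (a) and (b) it follows that
$$(d+L)L^2\rho^2\to0.\tag{10}$$

Consider any state with $|A|>m$, regular or not. Then $\operatorname{rank}P\ge|A|/2\ge L^2/2$. The following three bounds are likely:
$$|u|^2\ge|A|/4,\qquad(f\cdot u)^2\le CL|f_A|^2,\qquad|f_A|^2\le2\sum_kf_k^2u_k^2+C(d+L)\rho^2.\tag{11}$$
The first two are chi-square and Gaussian tail bounds. For the third, apply (T3) to the $\rho$-Lipschitz function $(\sum_kf_k^2u_k^2)^{1/2}$ of $g$. Its second moment is $\sum_kf_k^2P_{kk}\ge|f_A|^2-d\rho^2$.

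When (11) holds,
$$(f\cdot\Delta)^2\le CL\sum_kf_k^2\Delta_k^2+CL(d+L)\rho^2\,\frac{|\Delta|^2}{|A|}.\tag{12}$$

A $[0,1]$-valued martingale at position $x$ has expected remaining quadratic variation at most $v(x)$. Lemma 4 therefore gives
$$\mathbb E\sum_{\tau\le t<\tau_*}\sum_kf_k^2\Delta_{t,k}^2\le\|f\|_v^2\,\mathbb E\|H_\tau\|=O(L^{-9/8}).$$
Similarly, once $|A_t|\le2^i$, the expected sum of all later $|\Delta_t|^2$ is at most $2^i/4$. Summing over the dyadic ranges of $|A_t|$ gives
$$\mathbb E\sum_{t<\tau_*}\frac{|\Delta_t|^2}{|A_t|}\le CL.\tag{13}$$

Steps at which (11) fails contribute $o(1)$ in expectation, since $|f\cdot\Delta_t|\le N$. By orthogonality of martingale increments and (10)–(13),
$$\mathbb E\big(f\cdot(z_{\tau_*}-z_\tau)\big)^2\le CL^{-1/8}+CL^2(d+L)\rho^2+o(1)\to0 .$$

### The last $m$ units

In case (a), the last term of (9) is at most $m\rho\to0$ in absolute value. In case (b), each rounding step satisfies $(f\cdot\Delta)^2\le2\sum_kf_k^2\Delta_k^2$. So the second moment of the last term is at most $m\rho^2/2\to0$. ∎

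## 7. Proof of Theorem 2(ii)

We have $\widehat V=R(\widehat G)$, where
$$\widehat G=I+\sum_k(1-p_k)(S_k-p_k)M_k .$$
It suffices to show that $\|\widehat G-I\|\to0$ in probability. Split $S-p$ at $\tau$ and $\tau_*$, as in (9).

*Up to $\tau$.* Lemma 2 applies with $\alpha_{t,k}=1-p_k$.

*From $\tau$ to $\tau_*$.* The matrices $G_t$ decrease, so (5) gives $s_*G_\tau\preceq2I$ w.h.p. We may therefore restrict to the event $G_\tau\preceq I$, which is determined at time $\tau$.

Let $Z_t=\sum_k(1-p_k)u_{t,k}M_k$. By (4), (T1) and (11), it is likely that $\|Z_t\|^2\le ChL$ and $|u_t|^2\ge|A_t|/4$. The latter implies $\lambda_t^2\le4|\Delta_t|^2/|A_t|\le4$. Multiply $\lambda_tZ_t$ by the indicator of these two events. The resulting martingale has increments of norm $O(\sqrt{hL})$. By (13) and Markov's inequality, its predictable variation has norm at most $hL^3$ with probability tending to 1. By (T2) it tends to 0 in probability.

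*After $\tau_*$.* In case (a), this part has norm at most $mh\to0$.

In case (b), it is a martingale with increments of norm at most $2h$. Its predictable variation is at most $2h(\max_kQ_k)G_\tau$, where $Q_k$ is the predictable quadratic variation of coordinate $k$ during rounding. The conditional expected remainder of $Q_k$ is always at most $1/4$. Expanding $Q_k^j$ over ordered time indices therefore gives $\mathbb EQ_k^j\le j!\,4^{-j}$. So $\mathbb Ee^{2Q_k}\le2$, and $\max_kQ_k\le L$ with probability at least $1-2/N$. Now (T2) finishes the proof. ∎

## 8. Proof of Theorem 3

In both examples $h=O(1/N)$, $f$ is bounded and $V\asymp N$, so (H) and (a) hold. Since $d=1$ and $a_k>0$, the fast direction is unique up to scale.

### (i) A fixed list

Let $N=4M+3$ and $p_k=\frac12$. Take
$$a=(1,2,1,\ 2,2,2,\dots),\qquad f=(0,0,0,\ 1,1,-1,-1,\ 1,1,-1,-1,\dots).$$
Then $a\cdot f=0$ and $V=M$.

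The first step sends $(z_1,z_2)$ to $(1,\frac14)$ or $(0,\frac34)$. In the first case, the second step sends $(z_2,z_3)$ to $(0,1)$ or $(\frac12,0)$, with equal probability. The second case is symmetric. There are thus two equally likely outcomes.

* Units 1, 2, 3 are all decided. The method then selects one unit from each pair $(4,5),(6,7),\dots$, and $D=0$.
* Unit 2 remains at $\frac12$. The pairs are then $(2,4),(5,6),(7,8),\dots$, and $D$ is a sum of $2M-1$ independent signs, plus $O(1)$.

This gives the limit $\frac12\delta_0+\frac12N(0,2)$.

### (ii) A shuffled list

Let $a_k=1$. Take $M$ units with $(p,f)=(\frac13,1)$, $M$ units with $(p,f)=(\frac23,0)$, and two special units with $(p,f)=(\frac12,0)$. Then $V/N\to1/18$.

Read the list one unit at a time. At most one unit already read is undecided; call it the carrier. Its value $x$ is the fractional part of the sum of the probabilities read, and $x=0$ means that there is no carrier.

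Suppose that a unit with probability $p$ meets the carrier. The increment of $f\cdot z$ has conditional variance $\min\{xp,(1-x)(1-p)\}$ if their $f$-values differ, and 0 otherwise. If $x+p=1$, both units are decided. Otherwise one of them is the next carrier, and it is the old one with probability
$$\frac x{x+p}\ \text{ if }x+p<1,\qquad\frac{1-x}{2-x-p}\ \text{ if }x+p>1 .$$
Between the two special units, $x\in\{\frac16,\frac12,\frac56\}$. Elsewhere, $x\in\{0,\frac13,\frac23\}$.

First suppose that the two ordinary types arrive independently with equal probabilities. In each regime, $x$ and the carrier's $f$-value form a finite Markov chain. In any stationary law, $x$ is uniform. The conditional probabilities $\alpha_x$ that the carrier has $f=1$ satisfy
$$4\alpha_{1/3}=2+\alpha_{2/3},\qquad4\alpha_{2/3}=1+\alpha_{1/3},$$
$$10\alpha_{1/6}=4+3\alpha_{1/2}+\alpha_{5/6},\quad6\alpha_{1/2}=2+\alpha_{1/6}+\alpha_{5/6},\quad10\alpha_{5/6}=2+\alpha_{1/6}+3\alpha_{1/2}.$$
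The unique solutions are $(\frac35,\frac25)$ and $(\frac{13}{22},\frac12,\frac9{22})$. So each chain has a unique stationary law. The stationary mean variances per unit are
$$\tfrac13\Big(0+\tfrac4{45}+\tfrac4{45}\Big)=\tfrac8{135},\qquad\tfrac13\Big(\tfrac{35}{792}+\tfrac1{12}+\tfrac{35}{792}\Big)=\tfrac{17}{297}.$$

Return to the shuffled list. Condition on the positions of the special units, and suppose that their distance divided by $N$ tends to $\upsilon$. Fix $\epsilon>0$ and cut the list into blocks of fixed length $b$.

Before the last $\epsilon N$ units, each ordinary type forms a fraction $\frac12+o_P(1)$ of the unread units, uniformly along the list. Given the past, a block without a special unit is therefore within $o_P(1)$ in total variation of an independent block. By uniqueness of the stationary law, its conditional mean variance per unit is the stationary value, up to $o_P(1)$ and an error that vanishes as $b\to\infty$. This holds for every starting state.

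Apply the weak law for bounded martingale differences to the block sums. Then let $b\to\infty$ and $\epsilon\to0$. The sum of all conditional variances, divided by $V$, converges in probability to
$$18\Big(\tfrac8{135}(1-\upsilon)+\tfrac{17}{297}\upsilon\Big)=\tfrac{16}{15}(1-\upsilon)+\tfrac{34}{33}\upsilon .$$
The increments are bounded, so (T4) gives conditional normality with this variance. Averaging over the two positions gives the mixture $N(0,\Lambda)$. It is not normal, because its fourth moment $3\mathbb E\Lambda^2$ exceeds $3(\mathbb E\Lambda)^2$. ∎

Theorem 3 shows that a central limit theorem for fast directions needs hypotheses beyond (H). We do not determine such hypotheses here.
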